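# Classification of actions of amenable locally compact groups on injective von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all actions of amenable second countable locally compact groups on injective von Neumann algebras with separable predual, up to cocycle conjugacy after tensoring with the trivial action on the hyperfinite II$_\infty$ factor. The complete invariant is a relative commutant in a crossed product, with its natural action and coaction. We deduce that every such group has exactly one strictly outer action on the hyperfinite II$_1$ factor up to cocycle conjugacy, as conjectured by Houdayer and Marrakchi.

## 1. Introduction

Throughout, groups are locally compact and second countable, and actions are continuous. Apart from ultrapowers, Hilbert spaces and preduals are separable. Let $R$ be the hyperfinite II$_1$ factor and $R_{0,1}=R\otimes B(\ell^2)$. We write $\alpha\simeq\beta$ for cocycle conjugacy: $\sigma\alpha_g\sigma^{-1}=\operatorname{Ad}(v_g)\beta_g$ for an isomorphism $\sigma$ and a continuous unitary $\beta$-cocycle $v$.

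### Previous results

Connes introduced the bicentralizer to finish the classification of injective factors, which Haagerup completed [Ha87]. Marrakchi [Ma25] conjectured that bicentralizers of inclusions are computed by relative commutants in crossed products. Connes' conjecture is now a theorem of Houdayer and Marrakchi [HM26], and the relative conjecture is proved in [OAI26a, Zh26]. Kadison's problem for subfactors with expectation is solved in [Ma26].

The corresponding classification problem for group actions has remained open. The main known cases are these.

- Actions of discrete amenable groups on injective factors were classified by Connes, Jones, Ocneanu, Sutherland, Takesaki, Kawahigashi and Katayama; see [Oc85, KST98].
- Actions of compact abelian groups are treated in [JT84, KT92]. A compact group has a unique minimal action on $R$ [MT07].
- Flows on $R$ were classified by Kawahigashi [Ka89], Masuda–Tomatsu [MT16] and Houdayer–Marrakchi [HM26]. Shimada [Sh14] classified Rokhlin actions of abelian groups.
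- Nishihara [Ni26] proved that an amenable group with a compact open subgroup has a unique strictly outer action on $R$.

An action on a factor $M$ is *strictly outer* if $M'\cap(M\rtimes G)=\mathbb C$. Houdayer and Marrakchi conjecture that every amenable group has a unique strictly outer action on $R$, and that this action has trivial bicentralizer and the Rokhlin property [HM26, Conjecture H]. To my knowledge this was open already for $G=\mathbb R^2$.

### New results

For an action $\alpha:G\curvearrowright M$, put
$$D(\alpha)=M'\cap(M\rtimes_\alpha G).$$
This algebra carries the action $\operatorname{Ad}u_g$ of $G$. It also carries the restriction $\delta:D(\alpha)\to D(\alpha)\otimes L(G)$ of the dual coaction $\delta(xu_g)=xu_g\otimes\lambda_g$. By $D(\alpha)\cong D(\beta)$ we mean an isomorphism preserving both structures. This is a cocycle conjugacy invariant, and it is unchanged by tensoring with the trivial action on a factor.

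Let $(c(M),\tau,\theta)$ be the core of $M$, with $\tau\theta_t=e^{-t}\tau$. Let $\tilde\alpha$ be the canonical extension of $\alpha$ to $c(M)$, and let $\alpha^c_{(g,t)}=\tilde\alpha_g\theta_t$ be the resulting action of $G\times\mathbb R$.

**Theorem A.** *Let $G$ be amenable.*

1. *For any actions $\alpha,\beta$ of $G$ on injective von Neumann algebras,*
$$\alpha\otimes\mathrm{id}_{R_{0,1}}\simeq\beta\otimes\mathrm{id}_{R_{0,1}}\iff D(\alpha^c)\cong D(\beta^c).$$
2. *For any actions $\alpha,\beta$ of $G$ on $R$,*
$$\alpha\otimes\mathrm{id}_R\simeq\beta\otimes\mathrm{id}_R\iff D(\alpha)\cong D(\beta).$$

For a discrete group acting on $R$, $D(\alpha)$ encodes the characteristic invariant. For the trivial group, $D(\alpha^c)$ is the flow of weights. For properly infinite $M$, the algebra $D(\alpha^c)$ is the algebraic bicentralizer of $M\subset M\rtimes G$ at a dominant weight, in the sense of [Ma25, §6].

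The stabilization cannot be omitted in general. The ergodic action of $\mathbb T^2$ on an irrational rotation factor has a type I crossed product, while its tensor product with $\mathrm{id}_R$ does not. In the strictly outer case we remove the stabilization.

Following [HM26], the bicentralizer $\mathrm B(R,\alpha)$ consists of the $x\in R$ such that $\|[x,y_i]\|_2\to0$ for every bounded net $(y_i)$ with $\|\alpha_g(y_i)-y_i\|_2\to0$ locally uniformly in $g$.

**Theorem B.** *An amenable group has exactly one strictly outer action on $R$ up to cocycle conjugacy. For an action of such a group on $R$, the following are equivalent: (i) it has the Rokhlin property of [HM26]; (ii) it is faithful and has trivial bicentralizer; (iii) it is strictly outer.*

The equivalence of (i) and (ii) is [HM26, Theorem F], and strictly outer actions exist by [Va05]. We prove the rest.

**Theorem C.** *Let $G$ be amenable. Consider actions $\alpha$ of $G$ on injective factors $M$ of type II$_\infty$ or III such that $M'\cap(c(M)\rtimes_{\tilde\alpha}G)=Z(c(M))$. Two such actions are cocycle conjugate if and only if some isomorphism of the flows of weights intertwines their Connes–Takesaki modules $\tilde\alpha|_{Z(c(M))}$.*

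We do not determine the range of the invariant in Theorem A, and we do not treat non-injective algebras.

### Method

The main new step is in Sections 3 and 4. A martingale argument for standard forms turns an isomorphism of invariants into an equivariant bimodule that is invertible up to weak containment. Sections 5–7 turn such a bimodule into a cocycle conjugacy. No Rokhlin lemma or bicentralizer theorem is used.

Several tools are borrowed. Weak containment of equivariant bimodules was linked to this problem in [HM26]. Formula (3.1) is due to Pusz–Woronowicz [PW75], and Kosaki [Ko86] used formulas of this kind for convergence theorems. Lemma 6.1 is a version of the ultrapower implementation of binormal states in [Ma25, §2], which goes back to [Ha85]; see also [OAI26b]. Proposition 6.2 is modelled on Haagerup's approximate unitary equivalence theorem [Ha89]. Section 7 uses Connes' joint distribution trick [Co76].

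## 2. Equivariant bimodules

We use standard forms, Connes fusion and crossed products as in [Ta03]. An injective algebra is generated by an increasing sequence of finite-dimensional subalgebras. It is also semidiscrete: its identity map is a pointwise $\sigma$-weak limit of factorizations through matrix algebras by normal unital completely positive (ucp) maps [Co76, Ta03]. The Powers–Størmer inequality states that $\|\varphi^{1/2}-\psi^{1/2}\|^2\le\|\varphi-\psi\|$.

Fix a group $\Gamma$ with a left Haar measure. A *$\Gamma$-algebra* is a von Neumann algebra with an action of $\Gamma$, denoted by $\gamma$. Between $\Gamma$-algebras, a *bimodule* means a normal Hilbert bimodule with a continuous unitary representation $U$ of $\Gamma$ such that
$$U_g(x\xi y)=\gamma_g(x)(U_g\xi)\gamma_g(y).$$
The standard form $L^2(N)$ carries the canonical implementation. Conjugates and fusion products are again equivariant; see [DD24]. For a bimodule $K$ with right algebra $Q$, Sauvageot's isomorphism [Sa83]
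$$K\otimes_Q\overline K\cong L^2(\operatorname{End}(K_Q))\tag{2.1}$$
is canonical. Hence it is equivariant for the action $\operatorname{Ad}U$ on $\operatorname{End}(K_Q)$.

The *marginals* of $\xi\in K$ are the functionals $x\mapsto\langle x\xi,\xi\rangle$ and $y\mapsto\langle\xi y,\xi\rangle$.

Write $K\prec K'$ if, for all $\xi_1,\dots,\xi_m\in K$, there is a net of tuples $\xi^i_1,\dots,\xi^i_m\in K'^{\oplus\infty}$ such that
$$\langle x(U_g\xi^i_k)y,\xi^i_l\rangle\to\langle x(U_g\xi_k)y,\xi_l\rangle\tag{2.2}$$
for all $x,y,k,l$, locally uniformly in $g$. This relation is transitive and ignores multiplicities. It suffices to check it on a total set of vectors.

**Lemma 2.1.** *Suppose $K\prec K'$.*

1. *The tuples can be chosen so that their marginals converge in norm. Then (2.2) is uniform for $g$ in a compact set and $x,y$ in bounded $*$-strongly compact sets.*
2. *Fusion with a fixed bimodule, on either side, preserves $\prec$.*

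*Proof.* (1) The marginals converge weakly in the preduals. Convex combinations of coefficients are realized by direct sums, so Mazur's theorem gives norm convergence. Uniformity follows from
$$|\langle x\zeta y,\eta\rangle|\le\|\zeta\|\min\big(\|y\|\|x^*\eta\|,\ \|x\|\|\eta y^*\|\big).$$

(2) Let $L$ be a $Q$–$S$ bimodule. Write $L=(L^2(Q)\otimes\ell^2)p$ as a space of rows, with $p\in Q\otimes B(\ell^2)$. Then $S$ acts through a normal homomorphism $\pi:S\to p(Q\otimes B(\ell^2))p$. The group acts by $\zeta\mapsto((U_g\otimes1)\zeta)w_g$ for a $*$-strongly continuous family of partial isometries $w_g=\gamma_g(p)w_gp$.

The same formulas describe $K\otimes_QL=(K\otimes\ell^2)p$. The vectors $(\xi\otimes\delta_j)p$ are total, and their coefficients are
$$\langle x(U_g\xi)(w_g\pi(s))_{jk},\eta\rangle.$$
Now apply (1). Conjugation handles fusion on the other side. ∎

## 3. A martingale principle

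**Lemma 3.1.** *Let $Q\subset B$ and $Q\subset B_n$ be inclusions of $\Gamma$-algebras. Let $\Theta_n:B_n\to B$ be normal equivariant ucp maps with $\Theta_n|_Q=\mathrm{id}$. Suppose that each $b$ in a weakly dense $*$-subalgebra of $B$ admits elements $b_n\in B_n$ such that, $\sigma$-weakly,*
$$\Theta_n(b_n)\to b,\qquad\Theta_n(b_n^*b_n)\to b^*b,\qquad\Theta_n(b_nb_n^*)\to bb^*.$$
*Then $L^2(B)\prec\bigoplus_nL^2(B_n)$ as $Q$–$Q$ bimodules.*

*Proof.* For $\varphi,\psi\in B_*^+$, $x\in B$ and $t>0$, put
$$I(t)=\inf_{b\in B}\big[t\,\varphi((x-b)^*(x-b))+\psi(bb^*)\big].$$
Then
$$\langle x\varphi^{1/2},\psi^{1/2}x\rangle=\frac1\pi\int_0^\infty I(t)\,t^{-3/2}\,dt.\tag{3.1}$$
To see this, suppose first that $\varphi,\psi$ are faithful, and let $\Delta$ be the relative modular operator. We have $\Delta^{1/2}b\varphi^{1/2}=\psi^{1/2}b$, and $B\varphi^{1/2}$ is a core for $\Delta^{1/2}$. Hence
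$$I(t)=\langle t\Delta(t+\Delta)^{-1}x\varphi^{1/2},x\varphi^{1/2}\rangle.$$
Now use $\int_0^\infty r(t+r)^{-1}t^{-1/2}dt=\pi\sqrt r$. In general, add $\varepsilon$ times a faithful state to $\varphi$ and $\psi$, and let $\varepsilon\downarrow0$.

Take $x\in Q$. Put $\varphi_n=\varphi\Theta_n$ and $\psi_n=\psi\Theta_n$, and let $I_n(t)$ be the corresponding infimum over $B_n$. The Schwarz inequality gives $I_n(t)\ge I(t)$. The maps $\Theta_n$ are $Q$-bimodular, so the hypothesis and Kaplansky's theorem give $\limsup_nI_n(t)\le I(t)$. Moreover,
$$I_n(t)\le\min\big(t\varphi(x^*x),\psi(xx^*)\big).$$
Dominated convergence in (3.1) and polarization yield
$$\langle x\varphi_n^{1/2}y,\psi_n^{1/2}\rangle\to\langle x\varphi^{1/2}y,\psi^{1/2}\rangle\qquad(x,y\in Q).$$
Since $U_g\varphi_n^{1/2}=(\varphi\gamma_g^{-1}\Theta_n)^{1/2}$, this gives (2.2) for each $g$. By Powers–Størmer, the maps $g\mapsto U_g\varphi_n^{1/2}$ are equicontinuous, so the convergence is locally uniform. Positive vectors are total in $L^2(B)$. ∎

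**Corollary 3.2.** *Suppose $B=Q\vee F$, where $F$ is injective, commutes with $Q$, and is fixed pointwise by $\Gamma$. Then $L^2(B)\prec L^2(Q)$.*

*Proof.* Let $F_n$ be increasing finite-dimensional subalgebras generating $F$. Apply Lemma 3.1 to the inclusions of $B_n=Q\vee F_n$ into $B$. Each $B_n$ is a finite sum of algebras $Qz\otimes M_d$, with $z$ an invariant central projection and with the trivial action on $M_d$. So $L^2(B_n)$ embeds in a multiple of $L^2(Q)$. ∎

## 4. From the invariant to a bimodule

An $N_1$–$N_2$ bimodule $H$ is a *weak equivalence* if both algebras act faithfully and
$$H\otimes_{N_2}\overline H\prec L^2(N_1),\qquad\overline H\otimes_{N_1}H\prec L^2(N_2).$$

Let $N$ be a $\Gamma$-algebra and $D=D(\gamma)$. On $X=L^2(\Gamma,L^2(N))$, define
$$(x\xi)(s)=x\xi(s),\qquad(U_g\xi)(s)=U^N_g\xi(g^{-1}s),$$
$$(\rho(y)\xi)(s)=\xi(s)\gamma_s(y),\qquad(V_g\xi)(s)=\Delta_\Gamma(g)^{1/2}\xi(sg).$$
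We use the following standard facts [Ha78], [Ta03, Chapter X].

- $X$ is the standard form of $N\rtimes\Gamma=N\vee U(\Gamma)$, whose commutant is $\rho(N)\vee V(\Gamma)$.
- This construction is natural in $(N,\gamma)$. So an automorphism of $N$ commuting with $\gamma$ extends to $N\rtimes\Gamma$, and the canonical implementation of the extension acts pointwise on $X$.
- $(N\rtimes\Gamma)\cap L^\infty(\Gamma)'=N$, the fixed algebra of the dual coaction.

Put $A=N\vee\rho(N)$ and $\mathcal D=A'$. The representations $U$ and $V$ commute, and both normalize $A$ and $\mathcal D$.

**Lemma 4.1.** *We have $\mathcal D=D\vee L^\infty(\Gamma)$. An isomorphism $D(\gamma^1)\cong D(\gamma^2)$ extends to an isomorphism $\mathcal D_1\to\mathcal D_2$ intertwining both $\operatorname{Ad}U$ and $\operatorname{Ad}V$.*

*Proof.* Let $F=L^\infty(\Gamma)'=B(L^2(N))\otimes L^\infty(\Gamma)$. Then $B(X)=F\vee V(\Gamma)$ is the crossed product $F\rtimes\Gamma$, and $A\subset F$ is an invariant subalgebra. Thus $D'=A\vee V(\Gamma)=A\rtimes\Gamma$. Its intersection with $F$ is the fixed algebra of its dual coaction, namely $A$. Taking commutants proves the first claim.

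Define a unitary on $X\otimes L^2(\Gamma)$ by $(W\xi)(s,t)=\xi(t,t^{-1}s)$. Then
$$W(y\otimes1)W^*=\delta(y)\quad(y\in N\rtimes\Gamma),\qquad W(f\otimes1)W^*=1\otimes f\quad(f\in L^\infty(\Gamma)).$$
So $\mathcal D\cong\delta(D)\vee(1\otimes L^\infty(\Gamma))$, and the given isomorphism extends by the identity on $L^\infty(\Gamma)$. On $L^\infty(\Gamma)$, both actions are translations. On $D$, $\operatorname{Ad}V$ is trivial and $\operatorname{Ad}U$ is the given action. ∎

Let $Q=\mathcal D^{\mathrm{op}}$, with the $\Gamma$-action induced by $\operatorname{Ad}U$. Then $X$ is an $N$–$Q$ bimodule. Let $\kappa$ be the second, commuting action on $Q$, induced by $\operatorname{Ad}V$.

For a bimodule $K$ with right algebra $Q$, put $K^\kappa=L^2(\Gamma,K)$. The left algebra and $\Gamma$ act pointwise, and $(\xi q)(s)=\xi(s)\kappa_s(q)$. Thus $K^\kappa\cong K\otimes_QL^2(Q)^\kappa$.

**Proposition 4.2.** *Let $N$ be injective and $\Gamma$ amenable. Then:*

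1. $X\otimes_Q\overline X\cong L^2(A)\prec L^2(N)$;
2. $\overline X\otimes_NX\prec L^2(Q)^\kappa$;
3. *$X^\kappa$ is a multiple of $X$.*

*Proof.* (1) Apply (2.1) and Corollary 3.2, noting that $\operatorname{Ad}U$ fixes $\rho(N)$.

(3) The unitary $\xi\mapsto(s\mapsto V_s\xi(s))$ carries the untwisted right action on $L^2(\Gamma,X)$ to the twisted one. It commutes with $N$ and $U$.

(2) By (2.1), $\overline X\otimes_NX=L^2(B)$ with $B=(N')^{\mathrm{op}}$. The facts above give $N'=\rho(N)\vee L^\infty(\Gamma)\vee V(\Gamma)$. Hence $B$ is generated by
$$C=Q\vee\rho(N)^{\mathrm{op}}\qquad\text{and}\qquad v_s=(V_s^*)^{\mathrm{op}}\quad(s\in\Gamma).$$
The representation $v$ is fixed by the action of $\Gamma$, normalizes $C$, and implements $\kappa$ on $Q$. Realize the crossed product of $C$ by $\operatorname{Ad}v$ as
$$\widetilde C=(C\otimes1)\vee\{v_s\otimes\lambda_s:s\in\Gamma\}''\subset B\otimes B(L^2(\Gamma)),$$
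with $\Gamma$ acting on the first leg.

By amenability there are almost invariant unit vectors $\eta_n\in L^2(\Gamma)$. The slice maps $\Theta_n=\mathrm{id}\otimes\omega_{\eta_n}:\widetilde C\to B$ are normal, equivariant and ucp. They satisfy
$$\Theta_n(cv_s\otimes\lambda_s)=\langle\lambda_s\eta_n,\eta_n\rangle\,cv_s\to cv_s.$$
Apply Lemma 3.1, lifting a finite sum $\sum c_kv_{s_k}$ to $\sum c_kv_{s_k}\otimes\lambda_{s_k}$. This gives $L^2(B)\prec L^2(\widetilde C)$.

By the description of the standard form of a crossed product, $L^2(\widetilde C)=L^2(C)^\kappa$ as $Q$–$Q$ bimodules. The algebra $\rho(N)^{\mathrm{op}}$ is injective, commutes with $Q$ and is fixed by $\Gamma$. So Corollary 3.2 gives $L^2(C)\prec L^2(Q)$, and Lemma 2.1 gives $L^2(C)^\kappa\prec L^2(Q)^\kappa$. ∎

**Theorem 4.3.** *Let $\Gamma$ be amenable, and let $N_1,N_2$ be injective $\Gamma$-algebras with $D(\gamma^1)\cong D(\gamma^2)$. There is a weak equivalence $H$ between them. Moreover, $H\otimes L^2(R_{0,1})\otimes L^2(R_{0,1})$, with the coarse structure on the last two legs, is a weak equivalence between the algebras $N_i\otimes R_{0,1}$.*

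*Proof.* By Lemma 4.1, identify $Q_1=Q_2=Q$, respecting both actions. Put $H=X_1\otimes_Q\overline{X_2}$. All the algebras act faithfully on the $X_i$, so $N_1$ and $N_2$ act faithfully on $H$. By Lemma 2.1 and Proposition 4.2,
$$H\otimes_{N_2}\overline H=X_1\otimes_Q(\overline{X_2}\otimes_{N_2}X_2)\otimes_Q\overline{X_1}\prec X_1^\kappa\otimes_Q\overline{X_1}\prec L^2(N_1).$$
The other containment is symmetric. For the last assertion, apply the same construction to $N_i\otimes R_{0,1}$. This replaces $X_i$ by $X_i\otimes L^2(R_{0,1})$ and leaves $Q$ unchanged. ∎

## 5. Subtracial vectors

Fix a continuous homomorphism $\chi:\Gamma\to(0,\infty)$. A *$\chi$-algebra* is a $\Gamma$-algebra with a faithful normal semifinite trace such that $\tau\gamma_g=\chi(g)\tau$. Write $N_1\simeq_\tau N_2$ for cocycle conjugacy through a trace-preserving isomorphism. In every bimodule, put
$$\gamma_g(\xi)=\chi(g)^{1/2}U_g\xi.$$
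On $L^2(N)=L^2(N,\tau)$ this extends the given action.

For each $\chi$-algebra $N$, fix a projection $e$ of finite trace and central support $1$. Put $P=eNe$ and
$$\mathcal H=\{v\in L^2(\Gamma,L^2(N)):v(g)=e\,v(g)\,\gamma_g(e)\text{ a.e.}\}.$$
This is an ordinary $P$–$P$ bimodule, with $(avb)(g)=av(g)\gamma_g(b)$. Its left action is faithful.

Call $v$ *bounded* if it has compact support and $\operatorname{ess\,sup}\|v(g)\|<\infty$. Then $\|av\|,\|va\|\le C\|a\|_2$ for $a\in P$, where $C$ depends only on the support and the bound. The bounded vectors
$$g\mapsto f(g)\,ex\gamma_g(e)\qquad(f\in C_c(\Gamma),\ x\in N)\tag{5.1}$$
are total in $\mathcal H$.

A vector $\xi$ in an $N_1$–$N_2$ bimodule $K$ is *subtracial* if
$$\|x\xi\|\le\|xe_1\|_2,\qquad\|\xi y\|\le\|e_2y\|_2\qquad(x\in N_1,\ y\in N_2).$$
Let $L_\xi:L^2(N_2)\to K$ be the contraction $y\mapsto\xi y$. For $x\in N_1$, define
$$\Phi^g_\xi(x)=L_\xi^*\,x\,L_{\gamma_g(\xi)}\in e_2N_2\gamma_g(e_2).$$
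Equivalently,
$$\tau(y^*\Phi^g_\xi(x))=\langle x\gamma_g(\xi),\xi y\rangle.\tag{5.2}$$
Both traces scale by $\chi$, so $\gamma_g(\xi)$ is subtracial for the projections $\gamma_g(e_i)$. Hence $\Phi^g_\xi$ is contractive for both the operator norm and the $2$-norm. Applying it pointwise gives a contraction $\Phi_\xi:\mathcal H_1\to\mathcal H_2$.

Conjugates and fusion products of subtracial vectors are subtracial, where $\xi\otimes\eta$ is formed using the trace of the middle algebra. We have $L_{\xi\otimes\eta}=(L_\xi\otimes1)L_\eta$ and $\gamma_g(\xi\otimes\eta)=\gamma_g(\xi)\otimes\gamma_g(\eta)$. Together with (5.2), this gives
$$\Phi_{\bar\xi}=\Phi_\xi^*,\qquad\Phi_{\xi\otimes\eta}=\Phi_\eta\Phi_\xi,\qquad\Phi_{u\xi}(v)=\Phi_\xi(u^*vu)\quad(u\in\mathcal U(P_1)).$$

A subtracial vector in $L^2(N)^{\oplus d}$ is a tuple $a=(a_i)$ in $P$ with $\sum a_ia_i^*\le e$ and $\sum a_i^*a_i\le e$. We call it a *subtracial tuple*. It satisfies $\Phi_a(v)=\sum a_i^*va_i$. For $v,w$ in any $P$–$P$ bimodule, expanding the squares gives
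$$\max\Big(\sum_i\|va_i-a_iw\|^2,\ \sum_i\|a_i^*v-wa_i^*\|^2\Big)\le\|v\|^2+\|w\|^2-2\operatorname{Re}\sum_i\langle a_i^*va_i,w\rangle.\tag{5.3}$$

**Lemma 5.1.** *Suppose the marginals of $\xi_n$ converge in norm to functionals dominated by $\tau(e_1\,\cdot)$ and $\tau(e_2\,\cdot)$. Then there are subtracial $\xi_n'$ with $\|\xi'_n-\xi_n\|\to0$.*

*Consequently, if $\zeta$ is subtracial in $K\prec L^2(N)$, its coefficient is a limit, in the sense of (2.2), of coefficients of finite subtracial tuples $a$. Along this approximation, $\Phi_a\to\Phi_\zeta$ weakly.*

*Proof.* We may replace $\xi_n$ by $e_1\xi_ne_2$. Let $h_n\in L^1(P_1)_+$ be the density of its left marginal, and put $c_n=\max(h_n,1)^{-1/2}$. The left marginal of $c_n\xi_n$ has density $\min(h_n,1)\le e_1$. Also,
$$\|\xi_n-c_n\xi_n\|^2\le\tau((h_n-e_1)_+)\to0.$$
Repeat on the right; this can only decrease the left marginal.

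For the consequence, use Lemma 2.1(1), truncate infinite tuples, and test (5.2) on the vectors (5.1). ∎

**Lemma 5.2.** *Let $N_1,N_2$ be properly infinite $\chi$-algebras, and let $\xi_n$ be subtracial vectors in a bimodule $H$. If $\Phi_{\xi_n}$ converges weakly to a unitary $\Phi$, then $N_1\simeq_\tau N_2$.*

*Proof.* We first realize $\Phi$ by a vector. Fix a free ultrafilter $\omega$ on $\mathbb N$. For bounded, compactly supported, $*$-strongly continuous functions $x:\Gamma\to N_1$ and $y:\Gamma\to N_2$, consider the sequence
$$\int U_g\big(x(g)\xi_ny(g)\big)\,dg.\tag{5.4}$$
Uniformly in $n$, its norm is at most
$$\int\min\big(\|x(g)e_1\|_2\|y(g)\|,\ \|x(g)\|\|e_2y(g)\|_2\big)\,dg.$$
Let $K$ be the closed span of these sequences in the Hilbert ultrapower $H^\omega$. It is invariant under $N_1$, $N_2$ and $\Gamma$. By the estimate, the algebras act normally on $K$, and the $\Gamma$-orbit maps of (5.4) are equicontinuous in $n$. So $K$ is a bimodule.

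The projection onto $K$ commutes with all three actions. Hence the projection $\xi$ of $(\xi_n)_n$ onto $K$ is subtracial. Pairing with the vectors (5.4) and using equicontinuity gives
$$\Big(\int f(g)\gamma_g(\xi_n)\,dg\Big)_n=\int f(g)\gamma_g(\xi)\,dg\qquad(f\in C_c(\Gamma)).$$
By (5.1) and (5.2), $\Phi_\xi=\Phi$.

Thus $\Phi^g_\xi:e_1L^2(N_1)\gamma_g(e_1)\to e_2L^2(N_2)\gamma_g(e_2)$ is unitary for almost every $g$. It is then unitary for every $g$, because $g\mapsto\|\Phi^g_\xi(x)\|_2-\|e_1x\gamma_g(e_1)\|_2$ is continuous, and likewise for $\bar\xi$.

For $x\in e_1N_1\gamma_g(e_1)$, the vectors $x\gamma_g(\xi)$ and $\xi\Phi^g_\xi(x)$ have norm at most $\|x\|_2$ and inner product $\|x\|_2^2$. Therefore
$$x\gamma_g(\xi)=\xi\,\Phi^g_\xi(x),\tag{5.5}$$
and both sides have norm $\|x\|_2$. Taking $g=1$ shows that $\sigma=\Phi^1_\xi$ is a trace-preserving $*$-isomorphism $P_1\to P_2$, with inverse $\Phi^1_{\bar\xi}$.

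Choose partial isometries $w_k\in N_1$, $k\in\mathbb N$, with $w_k^*w_k=e_1$, $\sum w_kw_k^*=1$ and $w_1=e_1$. Do the same in $N_2$. These extend $\sigma$ to a trace-preserving isomorphism $N_1\to N_2$. The map $x\xi y\mapsto\sigma(x)e_2y$ defines a unitary from $K_0=\overline{\operatorname{span}}\,N_1\xi N_2$ onto $L^2(N_2)$.

By (5.5), $\gamma_g(\xi)=\sum_kw_kw_k^*\gamma_g(\xi)$ lies in $K_0$. So $K_0$ is $\Gamma$-invariant, and we obtain a continuous representation $U'$ on $L^2(N_2)$. It implements $\gamma^2$ on the right and $\sigma\gamma^1\sigma^{-1}$ on the left. Hence $v_g=U'_gU_g^*$ belongs to $N_2$ and is the required cocycle. ∎

## 6. Uniqueness and intertwining

Fix a free ultrafilter $\omega$ on $\mathbb N$.

**Lemma 6.1.** *Let $P$ have a faithful normal finite trace, and let $\mathcal K$ be an ordinary $P$–$P$ bimodule. Let $v_{j,n}\in\mathcal K$, for $j,n\in\mathbb N$, satisfy $\|av_{j,n}\|,\|v_{j,n}a\|\le C_j\|a\|_2$. Consider the von Neumann algebra*
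$$\mathcal A=\Big\{(x_n)\in P^\omega:\lim_\omega\|[x_n,v_{j,n}]\|=\lim_\omega\|[x_n^*,v_{j,n}]\|=0\text{ for all }j\Big\}.$$
*Let $a^n=(a^n_i)_i$ be finite subtracial tuples such that, for every $j$,*
$$\lim_\omega\sum_i\big(\|[a^n_i,v_{j,n}]\|^2+\|[(a^n_i)^*,v_{j,n}]\|^2\big)=0.$$
*Suppose a bounded sequence $T_n\in B(L^2(P))$ satisfies $\lim_\omega\|T_nx_n\|_2=0$ for all $(x_n)\in\mathcal A$. Then $\lim_\omega\sum_i\|T_na^n_i\|_2^2=0$.*

*Proof.* The bounds on $v_{j,n}$ make $\mathcal A$ a well-defined $2$-norm closed $*$-subalgebra.

Passing to real and imaginary parts, assume that the $a^n_i$ are self-adjoint with $\sum_i(a^n_i)^2\le1$. Let $y_n=\sum_i\varepsilon_ia^n_i$ with independent uniform signs $\varepsilon_i$. Since $|\tau(abab)|\le\tau(a^2b^2)$ for self-adjoint $a,b$, we have $\mathbb E\,\tau(y_n^4)\le3\tau(1)$.

Let $x_n=F_L(y_n)$, where $F_L(t)=\max(-L,\min(t,L))$. Then
$$\|x_n\|\le L,\qquad\mathbb E\|x_n-y_n\|_2^2\le3\tau(1)/L^2.$$
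Left and right multiplication by $y_n$ are commuting self-adjoint operators, and $F_L$ is $1$-Lipschitz. So $\|[x_n,v]\|\le\|[y_n,v]\|$ for every $v$. It follows that
$$d_n=\sum_j2^{-j}\min(1,\|[x_n,v_{j,n}]\|)$$
satisfies $\lim_\omega\mathbb E\,d_n=0$.

Suppose that $c=\lim_\omega\sum_i\|T_na^n_i\|_2^2=\lim_\omega\mathbb E\|T_ny_n\|_2^2$ is positive. Fix $L$ with $\lim_\omega\mathbb E\|T_nx_n\|_2^2>c/2$. Choose $r_n>0$ with $r_n\to\infty$ and $r_n\mathbb E\,d_n\to0$ along $\omega$. For $\omega$-almost every $n$, some choice of signs gives
$$\|T_nx_n\|_2^2-r_nd_n>c/2.$$
The first term is bounded, so these choices satisfy $\lim_\omega d_n=0$. They define an element of $\mathcal A$ that contradicts the hypothesis. ∎

**Proposition 6.2.** *Let $N$ be a $\chi$-algebra and $K\prec L^2(N)$. Let $\zeta_n\in K$ be subtracial, with $\|\Phi_{\zeta_n}v\|\to\|v\|$ for all $v\in\mathcal H$. There are unitaries $u_n\in P$ such that*
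$$\lim_\omega\|\Phi_{\zeta_n}v-u_n^*vu_n\|=0\qquad(v\in\mathcal H).$$

*Proof.* Take a dense sequence of bounded vectors $v_j$, and put $w_{j,n}=\Phi_{\zeta_n}v_j$. For fixed $j$, these vectors are bounded with a common support and bound. Lemma 5.1 gives finite subtracial tuples $a^n$ with
$$\langle\Phi_{a^n}v_j,w_{j,n}\rangle\to\|v_j\|^2\qquad\text{for all }j.\tag{6.1}$$
By Cauchy–Schwarz, $\sum_i\|(a^n_i)^*v_j\|^2\to\|v_j\|^2$. The left action on $\mathcal H$ is faithful, so $\sum_ia^n_i(a^n_i)^*\to e$ weakly. Taking traces, both $\sum_ia^n_i(a^n_i)^*$ and $\sum_i(a^n_i)^*a^n_i$ converge to $e$ in $L^1(P)$.

Apply Lemma 6.1 to $M_2(P)$, the vectors $\operatorname{diag}(v_j,w_{j,n})\in M_2(\mathcal H)$, and the tuples $(a^n_i\otimes e_{12})_i$. Its hypothesis follows from (5.3) and (6.1).

The resulting algebra $\mathcal A$ contains $e_{11}$ and $e_{22}$. So a central element of $\mathcal A$ has the form $z=\operatorname{diag}(z_1,z_2)$. Taking for $T_n$ the commutator with a representative of $z$ gives
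$$\lim_\omega\sum_i\|z_{1,n}a^n_i-a^n_iz_{2,n}\|_2^2=0.$$
Pair with $a^n_i$ and sum over $i$ to get $\tau^\omega(z_1)=\tau^\omega(z_2)$. Hence $e_{11}$ and $e_{22}$ are equivalent in the finite algebra $\mathcal A$.

An implementing partial isometry is $u\otimes e_{12}$ with $u\in\mathcal U(P^\omega)$. Lift $u$ to unitaries $u_n$. Then $\lim_\omega\|u_nw_{j,n}-v_ju_n\|=0$ for every $j$, as required. ∎

Call a sequence of subtracial vectors $\xi_n$ *isometric* if $\Phi_{\xi_n}^*\Phi_{\xi_n}\to1$ strongly. Call it *coisometric* if $\Phi_{\xi_n}\Phi_{\xi_n}^*\to1$ strongly.

**Theorem 6.3.** *Let $H$ be a weak equivalence between properly infinite $\chi$-algebras. Suppose that, for some choice of $e_1,e_2$, it contains both an isometric and a coisometric sequence. Then $N_1\simeq_\tau N_2$.*

*Proof.* Let $\Sigma$ be the set of weak limits of $\Phi_{\xi_n}$ along isometric sequences in $H$. Define $\Sigma'$ in the same way for coisometric sequences. The unit ball of $B(\mathcal H_1,\mathcal H_2)$ is weakly compact and metrizable. So both sets are nonempty, and a diagonal argument shows that they are closed.

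*Claim.* Let $(\xi_n)$ be isometric, $F\subset\mathcal H_1$ finite, and $\varepsilon>0$. For infinitely many $n$ there is $\Psi\in\Sigma'$ with $\|(\Psi-\Phi_{\xi_n})v\|\le\varepsilon$ for all $v\in F$.

Fix a coisometric sequence $(\eta_m)$. Call $(n,m)$ *good* if some $u\in\mathcal U(P_1)$ satisfies $\|(\Phi_{u\eta_m}-\Phi_{\xi_n})v\|\le\varepsilon$ on $F$. Note that $\Phi_{u\eta}\Phi_{u\eta}^*=\Phi_\eta\Phi_\eta^*$. So if $n$ belongs to infinitely many good pairs, a weak cluster point provides $\Psi$.

Suppose that every large $n$ belongs to only finitely many good pairs. We can then choose $m(n)$ so large that $(n,m(n))$ is not good and
$$(1-\Phi_{\eta_{m(n)}}\Phi_{\eta_{m(n)}}^*)\Phi_{\xi_n}\to0\quad\text{strongly}.$$
The vectors $\zeta_n=\xi_n\otimes\bar\eta_{m(n)}$ lie in $H\otimes_{N_2}\overline H\prec L^2(N_1)$ and satisfy the hypothesis of Proposition 6.2. Thus there are unitaries $u_n$ with
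$$\lim_\omega\|\Phi_{\eta_{m(n)}}^*\Phi_{\xi_n}v-u_n^*vu_n\|=0.$$
Applying $\Phi_{\eta_{m(n)}}$ gives $\lim_\omega\|\Phi_{\xi_n}v-\Phi_{u_n\eta_{m(n)}}v\|=0$. This contradicts the choice of $m(n)$ and proves the claim.

The claim implies $\Sigma\subset\Sigma'$. Applying it to $\overline H$ gives the reverse inclusion. It then also shows that, for each $v$ and $\varepsilon>0$, the relatively open set
$$\{\Phi\in\Sigma:\|\Phi v\|>\|v\|-\varepsilon\}$$
is dense in $\Sigma$. The same holds for adjoints. By Baire's theorem, $\Sigma$ contains a unitary. Apply Lemma 5.2. ∎

## 7. Existence, and proof of Theorem A

Let $N$ be a $\chi$-algebra. Call a sequence $(k_n)$ in an $N$–$N$ bimodule *central* if both marginals converge in norm to $\tau(e\,\cdot)$ and
$$\|x\gamma_g(k_n)-k_nx\|\to0\qquad(g\in\Gamma,\ x\in eN\gamma_g(e)).$$

**Lemma 7.1.** *Let $\Gamma$ be amenable, $N$ an injective $\chi$-algebra, and $N\subset E$ an inclusion of $\Gamma$-algebras. Then $L^2(E)_+$ contains a central sequence.*

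*Proof.* A normal ucp map from $N$ to a matrix algebra extends to a normal ucp map on $E$. So semidiscreteness gives a net of normal ucp maps $\Theta_n:E\to N$ with $\Theta_n(x)\to x$ $\sigma$-weakly for $x\in N$. For $a\in L^1(N)$, put $j_n(a)=\tau(a\Theta_n(\cdot))\in E_*$.

Every cluster point of $(\Theta_n)$ is a conditional expectation, hence is $N$-bimodular. Therefore, for all $x\in N$ and $a\in L^1(N)$,
$$j_n(a)|_N-\tau(a\,\cdot)\to0,\qquad j_n(xa)-xj_n(a)\to0,\qquad j_n(ax)-j_n(a)x\to0\tag{7.1}$$
weakly. By Mazur's theorem, pass to a sequence of convex combinations for which (7.1) holds in norm, for $a$ in a countable dense subset of $L^1(N)_+$ and $x$ in a countable $*$-strongly dense subset of the unit ball. It then holds in norm for all $a$ and $x$, because $\|x\varphi\|^2\le\|\varphi\|\varphi(x^*x)$ for positive $\varphi$.

For a probability density $f$ on $\Gamma$, put $\Theta_n^f=\int f(s)\gamma_s\Theta_n\gamma_s^{-1}\,ds$. These maps again satisfy (7.1) in norm, by dominated convergence. Also,
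$$\|\gamma_g\Theta_n^f\gamma_g^{-1}-\Theta_n^f\|\le\|f(g^{-1}\cdot)-f\|_1.$$
By Reiter's condition and a diagonal argument, we may assume in addition that $\|\gamma_g\Theta_n-\Theta_n\gamma_g\|\to0$ for every $g$.

Put $k_n=j_n(e)^{1/2}$. Its marginals converge by (7.1). Trace scaling and Powers–Størmer give $\|\gamma_g(k_n)-j_n(\gamma_g(e))^{1/2}\|\to0$. For a contraction $x\in eN\gamma_g(e)$, put
$$S=\begin{pmatrix}0&x\\x^*&0\end{pmatrix},\qquad\Omega_n=\operatorname{diag}\big(j_n(e),j_n(\gamma_g(e))\big).$$
By (7.1), $\|[S,\Omega_n]\|\to0$, and so $\|[e^{iS},\Omega_n]\|\to0$. Powers–Størmer gives $\|[e^{iS},\Omega_n^{1/2}]\|\to0$. Since $S$ is a continuous function of $e^{iS}$, we get $\|[S,\Omega_n^{1/2}]\|\to0$. The upper right entry gives the required estimate. ∎

**Theorem 7.2.** *Let $\Gamma$ be amenable, and let $N_1^0,N_2^0$ be injective $\chi$-algebras with $D(\gamma^1)\cong D(\gamma^2)$. Then $N_1^0\otimes R_{0,1}\simeq_\tau N_2^0\otimes R_{0,1}$.*

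*Proof.* Put $N_i=N_i^0\otimes R_{0,1}$. Theorem 4.3 gives a weak equivalence
$$H=H_0\otimes L^2(R_{0,1})\otimes L^2(R_{0,1}).$$
Let $E=\operatorname{End}(H_{N_2})$.

*Choice of projections.* For $z\in Z(N_1)$, the identity $z\xi=\xi z$ holds in $L^2(N_1)$. It therefore holds in $L^2(E)\prec L^2(N_1)$. So $Z(N_1)\subset Z(E)=Z(N_2)$ as algebras on $H$. By symmetry the two centers coincide; call this algebra $Z$. Fix $e_1$. Since $N_2$ is of type II$_\infty$, we can choose $e_2$ with
$$\tau(ze_2)=\tau(ze_1)\qquad(z\in Z).\tag{7.2}$$
By symmetry and Theorem 6.3, it suffices to construct an isometric sequence.

*Almost central projections.* Let $\operatorname{Tr}$ be the trace on $E$ with $\operatorname{Tr}(L_\xi L_\xi^*)=\|\xi\|^2$. It is scaled by $\chi$, because $U_gL_\xi U_g^*=L_{\gamma_g(\xi)}$. The form of $H$ gives $E=E_0\otimes R_{0,1}$, where $N_1\subset E_0$ and $\Gamma$ acts trivially on the second factor. The trace is a product $\operatorname{Tr}_0\otimes\tau$.

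By Lemma 7.1, take a central sequence $k_n\in L^2(E_0,\operatorname{Tr}_0)_+$. Embed $L^\infty((0,\infty),ds)$ in $R_{0,1}$, preserving the trace. Define a projection $p_n\in E$ by
$$p_n(s)=1_{(s,\infty)}(k_n^2).$$
Then $\operatorname{Tr}(p_nx)=\operatorname{Tr}_0(k_n^2x)$ for $x\in N_1$.

For $h,k\in L^2(E_0)_+$ and $x\in E_0$, we have
$$\int_0^\infty\|x1_{(s,\infty)}(h^2)-1_{(s,\infty)}(k^2)x\|_2^2\,ds\le\|xh-kx\|_2\,\|xh+kx\|_2.$$
Indeed, for finite spectral decompositions $h=\sum\lambda_ih_i$ and $k=\sum\mu_jk'_j$, the left side is $\sum_{\lambda_i\ne\mu_j}|\lambda_i^2-\mu_j^2|\,\|k'_jxh_i\|_2^2$. Apply Cauchy–Schwarz, then approximate.

Hence $(p_n)$ is a central sequence in $L^2(E)$. In particular,
$$\|p_nx\gamma_g(p_n)\|_2\to\|x\|_2\qquad(x\in e_1N_1\gamma_g(e_1)).$$

*The isometric sequence.* By (7.2), $\operatorname{Tr}(p_n\,\cdot)-\tau(e_2\,\cdot)\to0$ in $Z_*$. Compare $p_n$ and $e_2$ in $\operatorname{End}((H\oplus L^2(N_2))_{N_2})$. This gives an $N_2$-linear partial isometry $L^2(N_2)\to H$ whose initial projection is at most $e_2$, and whose final projection $p_n'\le p_n$ satisfies $\operatorname{Tr}(p_n-p_n')\to0$. It equals $L_{\xi_n}$, where $\xi_n$ is the image of $e_2$.

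The marginals of $\xi_n$ converge in norm to $\tau(e_i\,\cdot)$. For $x\in e_1N_1\gamma_g(e_1)$,
$$\|L_{\xi_n}^*xL_{\gamma_g(\xi_n)}\|_2=\|p_n'x\gamma_g(p_n')\|_2\to\|x\|_2.$$
Replace $\xi_n$ by the subtracial vector $\xi_n'$ of Lemma 5.1. Since $\|L_\eta\|_2=\|\eta\|$, the left side changes by at most $(1+\chi(g)^{1/2})\|x\|\|\xi_n'-\xi_n\|$. Dominated convergence gives $\|\Phi_{\xi'_n}v\|\to\|v\|$ for bounded $v$, hence for all $v$. ∎

We need two descent observations.

**(a)** *For actions on II$_1$ factors, $\alpha\otimes\mathrm{id}_{B(\ell^2)}\simeq_\tau\beta\otimes\mathrm{id}_{B(\ell^2)}$ implies $\alpha\simeq\beta$.*

After composing with an inner automorphism, the isomorphism sends $1\otimes e_{11}$ to $1\otimes e_{11}$. The cocycle then commutes with this projection, and we compress.

**(b)** *For arbitrary actions, $\alpha\simeq\beta$ if and only if $\alpha^c\simeq\beta^c$.*

The forward implication holds because the canonical extension of $\operatorname{Ad}v$ is $\operatorname{Ad}v$. Conversely, suppose $\sigma\alpha^c\sigma^{-1}=\operatorname{Ad}(v)\beta^c$. Every unitary cocycle for a trace-scaling flow is a coboundary [CT77]. So, after an inner adjustment, $v_{(1,t)}=1$ for all $t$. Then $\sigma$ intertwines the flows $\theta$, and the cocycle identity shows that each $v_{(g,0)}$ is $\theta$-fixed. Restrict to the fixed algebras of $\theta$.

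**Proof of Theorem A.** Necessity follows from the invariance of $D$ and from (b).

For sufficiency in (1), apply Theorem 7.2 to the cores, with $\Gamma=G\times\mathbb R$ and $\chi(g,t)=e^{-t}$. Since $(\alpha\otimes\mathrm{id}_{R_{0,1}})^c=\alpha^c\otimes\mathrm{id}_{R_{0,1}}$, observation (b) concludes.

For (2), apply Theorem 7.2 with $\Gamma=G$ and $\chi=1$. Then apply (a) to $\alpha\otimes\mathrm{id}_R$ and $\beta\otimes\mathrm{id}_R$. ∎

## 8. Strictly outer actions

**Proposition 8.1.** *Let $\Gamma$ be amenable, and let $N$ be an injective $\chi$-algebra of type II$_\infty$ with $D(\gamma)=Z(N)$. Then $N\simeq_\tau N\otimes R_{0,1}$.*

*Proof.* Let $\mathcal A\subset P'\cap P^\omega$ consist of the sequences which, together with their adjoints, asymptotically commute with every vector of $L^2(P)\oplus\mathcal H$. This is the algebra of Lemma 6.1 for a dense sequence of bounded vectors not depending on $n$. We first show that $\mathcal A$ is of type II.

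*Step 1: two limit formulas.* Put $Z=Z(N)$. By Lemma 4.1, $A=Z'\otimes L^\infty(\Gamma)$, where the commutant is taken on $L^2(N)$. Thus $A$ is of type I. By (2.1), $eL^2(A)e$ is a multiple of $L^2(P)\otimes_ZL^2(P)$ as a $P$–$P$ bimodule. Writing $x^\natural$ for the center-valued trace of $P$, its coefficients are
$$\langle x(a\otimes b)y,a'\otimes b'\rangle=\tau\big((a'^*xa)^\natural(byb'^*)^\natural\big).$$
For $(x_n)\in P'\cap P^\omega$ and $a\in P$, Dixmier's averaging theorem gives $\lim_\omega\|(ax_n)^\natural-a^\natural x_n^\natural\|_2=0$.

By Lemmas 7.1 and 5.1, take a subtracial central sequence $(k_m)$ in $L^2(A)$. The preceding formulas and the norm convergence of its marginals give
$$\lim_m\lim_{n\to\omega}\langle x_nk_my_n,k_m\rangle=\tau^\omega(x^\natural y^\natural)\qquad(x,y\in P'\cap P^\omega).\tag{8.1}$$
For any finitely many pairs $(x,y)$, the same limits are attained along $k_{m(n)}$, for a suitable choice of $m(n)$ tending to infinity along $\omega$.

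Next let $m(n)\to\infty$ along $\omega$, and let $b,c\in P^\omega$. We claim that
$$byc=cyb\ \text{ for all }y\in\mathcal A\quad\Longrightarrow\quad\lim_\omega\|b_nk_{m(n)}c_n-c_nk_{m(n)}b_n\|=0.\tag{8.2}$$
Put $T_n\zeta=b_n\zeta c_n-c_n\zeta b_n$. By centrality and (5.2), $\Phi_{k_m}\to1$ weakly on $\mathcal H$, and $\Phi^1_{k_m}\to1$ weakly on $L^2(P)$. Since $L^2(A)\prec L^2(N)$, Lemma 5.1 gives subtracial tuples $a^n$ with the same two limits along $\omega$, and with
$$\Big|\sum_i\|T_na^n_i\|_2^2-\|T_nk_{m(n)}\|^2\Big|\le\frac1n.$$
By (5.3), Lemma 6.1 applies and proves (8.2).

*Step 2: $\mathcal A$ has no nonzero abelian projection.* Let $q\in\mathcal A$ be an abelian projection, represented by projections $q_n$. For $x\in q\mathcal Aq$, apply (8.2) with $b=x$ and $c=q$. Expanding the square and using (8.1) gives
$$\tau^\omega\big(q^\natural(x^*x)^\natural-|x^\natural|^2\big)=0.$$
The expression inside the trace is positive by Cauchy–Schwarz, so it vanishes. Expanding $\|q^\natural x-x^\natural q\|_2^2$ now gives $q^\natural x=x^\natural q$. The element $q^\natural$ is central in $P^\omega$, and its support dominates $q$. Hence every $x\in q\mathcal Aq$ commutes with all of $qP^\omega q$.

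By (8.1), choose $m(n)$ such that $\zeta_n=q_nk_{m(n)}q_n$ satisfies $\lim_\omega\|\zeta_n\|^2=\tau^\omega((q^\natural)^2)$.

The space $L^2(q_nAq_n)$ has no nonzero $q_nPq_n$-central vector. Such a vector would give a normal conditional expectation from a corner of the type I algebra $A$ onto a type II algebra. Therefore $0$ lies in the closed convex hull of the conjugates of $\zeta_n$ by $\mathcal U(q_nPq_n)$. So there is $w_n\in\mathcal U(q_nPq_n)$ with $\|[w_n,\zeta_n]\|\ge\|\zeta_n\|$.

Since $w=(w_n)$ commutes with $q\mathcal Aq$, we may apply (8.2) with $b=w$ and $c=q$. It gives $\lim_\omega\|\zeta_n\|=0$. Hence $q=0$.

*Step 3: absorption.* Take $N_1=N$ and $N_2=N\otimes R_{0,1}$. Let $e_1=e$ and $e_2=e\otimes f$, where $f$ has trace $1$, and identify $fR_{0,1}f=R$. Then $\mathcal H_2=\mathcal H\otimes L^2(R)$.

The bimodule $H=L^2(N_2)$ is a weak equivalence. Indeed, $H\otimes_{N_2}\overline H$ is a multiple of $L^2(N)$, and Corollary 3.2 gives
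$$\overline H\otimes_NH=L^2\big(N\otimes B(L^2(R_{0,1}))\big)\prec L^2(N_2).$$
Every unitary $u\in P\otimes R$ is a subtracial vector of $H$, and $\Phi_u(v)=u^*(v\otimes1)u$ is an isometry. It remains to find a coisometric sequence.

Let $(f_{ab})$ be matrix units of a unital copy of $M_d$ in $R$. By Step 2, $\mathcal A$ contains unital $d\times d$ matrix units $s_{ab}=(s_{ab,n})_n$. Lift the flip unitary $\sum_{a,b}s_{ab}\otimes f_{ba}$ to unitaries $u_n\in P\otimes M_d$. For $v\in\mathcal H$, the $u_n$ asymptotically commute with $v\otimes1$. Hence
$$\lim_\omega\|\Phi_{u_n}(s_{ab,n}v)-v\otimes f_{ab}\|=0.$$
Let $M_d$ increase to $R$ and diagonalize. This gives a coisometric sequence, and Theorem 6.3 applies. ∎

**Proof of Theorem B.** Let $\alpha,\beta$ be strictly outer actions on $R$. Proposition 8.1 and Theorem 7.2 give $\alpha\otimes\mathrm{id}_{B(\ell^2)}\simeq_\tau\beta\otimes\mathrm{id}_{B(\ell^2)}$. By (a), $\alpha\simeq\beta$.

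*(iii) ⇒ (ii).* A strictly outer action is faithful. Take $N=R$, $e=1$ and $\chi=1$. By Lemma 4.1 and Proposition 4.2,
$$L^2(A)=L^2(R)\otimes L^2(R)\otimes L^2(G)\prec L^2(R).$$
Let $\eta_n\in L^2(G)$ be almost invariant unit vectors. The vectors $\zeta_n=1\otimes1\otimes\eta_n$ are subtracial and almost invariant.

Fix $x\in\mathrm B(R,\alpha)$ with $\tau(x)=0$. Then $\|[x,\zeta_n]\|^2=2\|x\|_2^2$. Let $v_j=1_{C_j}\in\mathcal H$, where the $C_j$ are increasing compact sets whose interiors cover $G$. Lemma 5.1 gives subtracial tuples $a^n$ with
$$\langle\Phi_{a^n}v_j,v_j\rangle\to\|v_j\|^2,\qquad\sum_i\|[x,a^n_i]\|_2^2\to2\|x\|_2^2.$$

Let $\mathcal A$ be the algebra of Lemma 6.1 for the vectors $v_j$. For $(y_n)\in\mathcal A$, the functions $\ell_n(g)=\|\alpha_g(y_n)-y_n\|_2$ tend to $0$ in $L^2_{\mathrm{loc}}(G)$ along $\omega$. Average the inequality $\ell_n(g)\le\ell_n(gh)+\ell_n(h)$ over $h$ in a compact neighborhood of $1$. This shows that the convergence is locally uniform. So $x$ commutes with $\mathcal A$. By (5.3) and Lemma 6.1 with $T_n=[x,\cdot\,]$, we get $x=0$.

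*(ii) ⇒ (iii).* Realize $R\rtimes G$ in $R\otimes B(L^2(G))$, with $\pi(x)(s)=\alpha_{s^{-1}}(x)$. For a bounded almost invariant net $(y_i)$, we have $\pi(y_i)-y_i\otimes1\to0$ $*$-strongly. Hence all matrix entries of an element $d\in D(\alpha)$ lie in $\mathrm B(R,\alpha)=\mathbb C$.

Thus $d=1\otimes d_0$, and $d_0$ commutes with multiplication by the functions $s\mapsto\tau(a\alpha_{s^{-1}}(x))$, for $a,x\in R$. By faithfulness these functions separate points, so they generate $L^\infty(G)$. Hence $d\in(R\rtimes G)\cap L^\infty(G)'=\pi(R)$, and $d$ is scalar. ∎

**Proof of Theorem C.** The module is a cocycle conjugacy invariant, which gives necessity.

For sufficiency, put $Z=Z(c(M))$. Since $M$ is fixed by $\theta$, the hypothesis gives
$$M'\cap\big((c(M)\rtimes G)\rtimes_\theta\mathbb R\big)=Z\rtimes_\theta\mathbb R.$$
The canonical unitaries $\varphi^{it}\in c(M)$ implement the dual action on $Z\rtimes_\theta\mathbb R$, whose fixed algebra is $Z$. Therefore $D(\alpha^c)=Z$. Its coaction is trivial, and its action is given by the module and the flow of weights.

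So two actions with isomorphic modules satisfy $D(\alpha^c)\cong D(\beta^c)$. Their cores are injective of type II$_\infty$. Proposition 8.1 and Theorem 7.2 give $\alpha^c\simeq\beta^c$, and (b) gives $\alpha\simeq\beta$. ∎
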